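\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem (A)}
\newtheorem*{thmB}{Theorem (B)}
\newtheorem*{thmC}{Theorem (C)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Id}{Id^{G}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Identities in large characteristic]{On the Identities of Finite Dimensional $G$-Graded Algebras in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and let $A$ be a $G$-graded associative algebra of dimension $N$ over an infinite field of characteristic $p$. We show that if $p$ is large with respect to $G$ and $N$, then all the graded identities of $A$ follow from finitely many multilinear ones, and $A$ has the graded codimension sequence of a complex algebra. In the special case of $m\times m$ matrices, this solves the finite basis problem, and Procesi's problem on generic matrices over the integers, for all but finitely many characteristics.
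\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be a finite dimensional associative algebra over a field. Two basic problems about its $T$-ideal of identities $Id(A)$ are to find generators for it and to compute its codimension sequence $c_n(A)=\dim P_n/(P_n\cap Id(A))$, where $P_n$ is the space of multilinear polynomials in $x_1,\dots,x_n$. In characteristic zero much is known. Kemer \cite{Ke1} proved that every $T$-ideal has a finite basis. Regev \cite{Re} found the asymptotics of the codimensions of matrices. For general $A$ the exponential part of the codimension growth was determined by Giambruno and Zaicev (see \cite{GZ}), and the polynomial part by Berele and Regev \cite{BR} and by Aljadeff, Janssens and Karasik \cite{AJK}.

Over an infinite field of characteristic $p>0$ the situation is different. Identities need not follow from multilinear ones, and for every $p$ there are $T$-ideals with no finite basis \cite{Be2}. If the number of variables is bounded, the finite basis property does hold, over infinite fields by Kemer \cite{Ke2} and over Noetherian rings by Belov \cite{Be3} (see also \cite{BRV}). These theorems give no control as the number of variables grows. The usual reduction to a bounded number of variables, by means of a Capelli identity, relies on complete reducibility and is not available in characteristic $p$.

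The main test case is the algebra $M_m(K)$ of $m\times m$ matrices over an infinite field $K$ of characteristic $p$. Does $Id(M_m(K))$ have a finite basis? Koshlukov \cite{Ko} showed that it does for $m=2$ and $p>2$; see \cite{Dr} for a survey. A related question of Procesi \cite{Pr1} concerns the natural map from the ring of generic $m\times m$ matrices over $\ZZ$ onto the ring of generic matrices over $\mathbb F_p$. Is its kernel generated by $p$? Schelter \cite{Sc} showed that it is not for $m=p=2$, and Kemer and Averyanov \cite{KA} obtained a positive result for two generic $3\times3$ matrices. To the best of our knowledge, for $m\ge3$ and an unbounded number of variables, neither question was known to have a positive answer for any $p$.

In this paper we answer both questions for all large $p$. We work with algebras graded by a finite group $G$; the trivial group gives the ordinary case. Let $K\langle X^G\rangle$ be the free algebra on variables $x_{i,g}$ of degree $g$, where $i\ge1$ and $g\in G$. The graded identities of $A$, that is, the polynomials which vanish whenever every $x_{i,g}$ takes a value in $A_g$, form the ideal $\Id(A)$. Let $P_n^G$ be the span of the monomials in which each of the indices $1,\dots,n$ occurs exactly once and no other index occurs, and put $c_n^G(A)=\dim P_n^G/(P_n^G\cap\Id(A))$. More generally, by the \emph{Hilbert series} of $A$ we mean the list of dimensions of all the multihomogeneous components of $K\langle X^G\rangle/\Id(A)$.

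The main result is:

\begin{thmA}
Given $G$ and $N$, there are integers $p_0,n_0$ and a finite list of $G$-graded complex algebras of dimension $N$ with the following property. Let $K$ be an infinite field of characteristic $0$ or $p>p_0$, and let $A$ be a $G$-graded $K$-algebra of dimension $N$. Then:
\begin{enumerate}
\item $\Id(A)$ is generated by multilinear identities of degree at most $n_0$. In particular it has a finite basis.
\item $A$ has the same Hilbert series, and so the same graded codimension sequence, as an algebra on the list.
\end{enumerate}
\end{thmA}

For matrices, any basis from characteristic zero will do.

\begin{thmB}
Let $\Sigma$ be a finite set of multilinear polynomials with integer coefficients which generates $Id(M_m(\mathbb Q))$. For all but finitely many primes $p$:
\begin{enumerate}
\item $\Sigma$ generates $Id(M_m(K))$ for every infinite field $K$ of characteristic $p$.
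\item The kernel of the map from the ring of generic $m\times m$ matrices over $\ZZ$, on countably many generators, onto the corresponding ring over $\mathbb F_p$ is generated by $p$.
\end{enumerate}
\end{thmB}

Karasik and Shpigelman \cite{KS} determined the codimension asymptotics of $G$-simple algebras in characteristic zero. Their theorem now passes to large characteristic.

\begin{thmC}
Given $G$ and $N$, the following holds for all large $p$. For every $G$-simple algebra $A$ of dimension $N$ over an algebraically closed field of characteristic $p$, there is a constant $\alpha>0$ such that
\[
c_n^G(A)\sim\alpha\, n^{\frac{1-\dim A_e}{2}}(\dim A)^n .
\]
\end{thmC}

We do not obtain an explicit value of $p_0$ or an explicit basis, and we prove nothing about small characteristics. Section \ref{sec:example} shows that $p_0$ must grow with $N$.

The idea of the proof is explained in Section \ref{sec:start}. As in \cite{KS}, we compare polynomials with matrix invariants by means of a polynomial that absorbs traces. Such polynomials come from the work of Razmyslov, Kemer \cite{Ke1} and Zubrilin \cite{Zu}. Belov \cite{Be1} used them to cut a relatively free algebra into modules over trace rings; see also \cite{AK2,Pr2}. Sections \ref{sec:fd} and \ref{sec:trace} are a version of this theory, with proofs, which keeps track of reduction modulo $p$. In Section \ref{sec:GL} we show that a module over a trace ring reduces well modulo $p$ uniformly in the number of variables. That argument adapts an idea of van der Kallen \cite{vdK}, and is close in spirit to the polarization theorem of Derksen and Makam \cite{DM}. Sections \ref{sec:spec} and \ref{sec:general} put the pieces together. The point of our theorems is the uniformity in the number of variables. For a fixed number of variables, questions of this kind belong to the theory of \cite{Be3}.

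\section{Getting started}\label{sec:start}

Algebras are associative and need not have a unit. The word ``graded'' refers to $G$, and $K$ always denotes an infinite field. We write $\cF_K$ for $K\langle X^G\rangle$ without a unit, $\cF_K^1$ for the same algebra with a unit adjoined, and $\cF=\cF_\CC$.

Put $x_i=\sum_g x_{i,g}$. If $a_1,a_2,\dots$ are arbitrary elements of a graded algebra $A$, then $f(a_1,a_2,\dots)$ denotes the value of $f$ at $x_{i,g}=(a_i)_g$. In this way an element of $P_n^G$, which we call \emph{multilinear}, defines a multilinear map $A^n\to A$. Likewise, any sequence $u_1,u_2,\dots\in\cF_K$ defines a graded endomorphism $x_i\mapsto u_i$ of $\cF_K$, called a \emph{substitution}. It is \emph{linear} if every $u_i$ is a linear combination of the $x_j$. A $T$-ideal is a graded ideal stable under substitutions.

If $\Sigma$ is a set of $G$-homogeneous multilinear polynomials, the $T$-ideal $\langle\Sigma\rangle$ which it generates is spanned by the elements $uf(u_1,\dots,u_n)u'$. Here $f\in\Sigma$, the $u_i$ are words, and $u,u'$ are words or $1$. We call such a $\Sigma$ a \emph{basis} of $\langle\Sigma\rangle$.

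\begin{thm}[\cite{Ke1,AK1}]\label{thm:specht}
Every $T$-ideal of $\cF$ which contains the graded identities of a finite dimensional graded algebra has a finite basis. Hence these $T$-ideals satisfy the ascending chain condition.
\end{thm}

The spaces we consider are multigraded by their degrees in $x_1,x_2,\dots$, where the degree in $x_i$ counts all the $x_{i,g}$. For such a space $M$, let $M(r)$ be the part involving only $x_1,\dots,x_r$, and let $M(r)_n$ be its component of total degree $n$. We write $|M|\le|M'|$ if $\dim M(r)_n\le\dim M'(r)_n$ for all $n$ and all large $r$.

For a finite dimensional vector space $U$, let $S_U$ be the ring of polynomial functions on $U\times U\times\cdots$, and let $\xi_i\in U\otimes S_U$ be the projection on the $i$th factor. If $U=A$ is a graded algebra, the map $f\mapsto f(\xi_1,\xi_2,\dots)$ into $A\otimes S_A$ has kernel $\Id(A)$.

\begin{defn}
A \emph{specialization} is a homomorphism $\sigma:\Lambda\to K$, where $\Lambda$ is a finitely generated subring of $\CC$ and $K$ is an infinite field. A statement holds \emph{for almost all $\sigma$} if there is a $\Lambda$ such that it holds for every specialization of $\Lambda$.
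\end{defn}

We are always free to enlarge $\Lambda$, so finitely many such statements hold simultaneously. A complex polynomial $f$ has a specialization $f_\sigma$ for almost all $\sigma$. So does a finite dimensional graded complex algebra $A$: choose a homogeneous basis and apply $\sigma$ to the structure constants. Two choices of basis give isomorphic algebras $A_\sigma$ for almost all $\sigma$.

\begin{lem}\label{lem:easy}
Let $\Sigma$ be a finite basis of $\Id(A)$, where $A$ is a finite dimensional graded complex algebra.
\begin{enumerate}
\item If $f\in\langle\Sigma\rangle$, then $f_\sigma\in\langle\Sigma_\sigma\rangle$ for almost all $\sigma$.
\item For almost all $\sigma$ we have $\langle\Sigma_\sigma\rangle\subseteq\Id(A_\sigma)$, and in every multidegree
\[
\dim\cF_K/\Id(A_\sigma)\ \le\ \dim\cF/\Id(A)\ \le\ \dim\cF_K/\langle\Sigma_\sigma\rangle .
\]
\end{enumerate}
\end{lem}

\begin{proof}
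For (1), put into $\Lambda$ the coefficients of one expression of $f$ as a consequence of $\Sigma$. For (2), note that the equations $f(\xi)=0$, $f\in\Sigma$, specialize, and that the rank of a matrix cannot increase under specialization.
\end{proof}

Everything will follow from the next statement.

\begin{thm}\label{thm:main}
Let $A$ be a finite dimensional graded complex algebra and let $\Sigma$ be a finite basis of $\Id(A)$. Then $\Id(A_\sigma)=\langle\Sigma_\sigma\rangle$ for almost all $\sigma$.
\end{thm}

By Lemma \ref{lem:easy}, the truth of this statement does not depend on the choice of $\Sigma$, and it implies that $A_\sigma$ and $A$ have the same Hilbert series. In any single multidegree the theorem is linear algebra. The difficulty is to find one $\Lambda$ for all multidegrees.

We argue by induction on $\Id(A)$. We find a nonidentity $\kappa$ such that the layer $(\Id(A)+\langle\kappa\rangle)/\Id(A)$ is a module over a commutative ring of traces, and we prove that this layer specializes well. The induction needs the following relation between algebras.

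\begin{defn}
Let $A,B$ be finite dimensional graded complex algebras. We say that $A$ \emph{dominates} $B$, and write $B\preceq A$, if $\Id(A_\sigma)\subseteq\Id(B_\sigma)$ for almost all $\sigma$.
\end{defn}

This relation is transitive, and it implies $\Id(A)\subseteq\Id(B)$. A finite product of algebras dominated by $A$ is dominated by $A$. So is every graded subalgebra of $A\otimes Z$, where $Z$ is a finite dimensional commutative algebra placed in degree $e$.

We shall use twice the following form of generic freeness.

\begin{lem}[{\cite[Lemma 8.1]{HR}}]\label{lem:HR}
Let $\Lambda$ be a Noetherian domain, and let $Z\subseteq S$ be finitely generated commutative $\Lambda$-algebras. Let $M$ be a finite $S$-module and let $H\subseteq M$ be a finite $Z$-submodule. Then $M/H$ becomes $\Lambda$-free after one nonzero element of $\Lambda$ is inverted.
\end{lem}

\section{Finite dimensional $G$-graded algebras}\label{sec:fd}

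Let $B$ be a finite dimensional graded complex algebra. Its radical $J$ is graded, and $B=D\oplus J$ for a graded subalgebra $D=D_1\oplus\dots\oplus D_q$ with $G$-simple summands \cite{SV}. By \cite{BSZ}, each $D_a$ has the form $\CC^\mu H\otimes M_m(\CC)$, where $H\le G$ and $\CC^\mu H$ is a twisted group algebra with basis $\beta_h$, $\beta_e=1$. The element $\beta_h\otimes e_{ij}$ has degree $\gamma_i^{-1}h\gamma_j$, for some $\gamma_1,\dots,\gamma_m\in G$. We call these elements, for all the summands together, the \emph{standard elements} of $D$. In particular there are only finitely many possibilities for $D$ in each dimension.

\begin{lem}\label{lem:finite}
If $\{B_i\}$ is a family of graded complex algebras of bounded dimension, then $\bigcap_i\Id(B_i)$ is the intersection over a finite subfamily.
\end{lem}

\begin{proof}
We may assume that $B_i=D\oplus J_i$ with a fixed $D$, and that $J_i^{t+1}=0$ with a fixed $t$. In the free product of $D$ and $\cF(t)$, let $\mathcal P$ be the span of the products in which each of the indices $1,\dots,t$ occurs at most once. This space is finite dimensional. Let $W_i\subseteq\mathcal P$ consist of the elements which vanish whenever $x_1,\dots,x_t$ take values in $J_i$.

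Given a multilinear $f$, replace at most $t$ of its arguments by distinct $x_j$, $j\le t$, and the others by elements of $D$. Then $f\in\Id(B_i)$ if and only if all the resulting elements of $\mathcal P$ lie in $W_i$. Now $\bigcap_iW_i$ is a finite intersection, and over $\CC$ a $T$-ideal is determined by its multilinear elements.
\end{proof}

The next proposition is a form of Kemer's lemmas; compare \cite{Ke1,AK1}.

\begin{prop}\label{prop:kemer}
Let $A\ne0$ be a finite dimensional graded complex algebra. There are $A_1,B\preceq A$ with $\Id(A)=\Id(A_1)\cap\Id(B)$, and a homogeneous multilinear polynomial $\kappa(x_1,\dots,x_k)\in\Id(A_1)\setminus\Id(B)$, with the following property. Let $d=\dim B/J$, and let $\rho:B\to M_d(\CC)$ be the action of $B$ on $B/J$ by left multiplication. Then for all $z,b_1,\dots,b_k\in B$,
\begin{equation}\label{eq:absorb}
\sum_{i=1}^d\kappa(b_1,\dots,zb_i,\dots,b_k)=\tr\rho(z)\cdot\kappa(b_1,\dots,b_k).
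\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $B$.} The \emph{parameter} of $B=D\oplus J$ is the pair $(\dim D,s)$, where $s\ge 0$ is minimal with $J^{s+1}=0$. Order parameters lexicographically. Consider the finite families of algebras dominated by $A$ whose common identities are exactly $\Id(A)$; the family $\{A\}$ is one of them. Order these families by comparing lexicographically their decreasing lists of parameters. This order is well founded, and a family becomes smaller when a member is replaced by finitely many algebras of smaller parameter. Take a minimal family. Let $B$ be one of its members and let $A_1$ be the product of the others.

The following algebras are dominated by $B$ and have smaller parameters: the subalgebras obtained by omitting one summand $D_a$ from $D\oplus J$, and, if $s\ge1$, the subalgebra
\[
D\oplus tJ\oplus\dots\oplus t^{s-1}J\subseteq B\otimes\CC[t]/(t^s).
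\]
By minimality there is a homogeneous multilinear $f\notin\Id(B)$ which is an identity of all these algebras and of $A_1$. Thus, if $f$ does not vanish on some arguments taken from $J$ and from the summands $D_a$, then
\begin{equation}\label{eq:full}
\text{exactly $s$ arguments lie in $J$, and every $D_a$ contains an argument.}
\end{equation}
If $D=0$, take $\kappa=f$; both sides of \eqref{eq:absorb} are zero. From now on $D\ne0$.

\emph{Step 2: inserting new variables.} Let $1_a$ be the unit of $D_a$, and let $1_0=1-\sum_a1_a$ in the unital hull of $B$. Choose a homogeneous basis of $J$ adapted to the Peirce decomposition with respect to $1_0$ and the idempotents $1\otimes e_{ii}$. Together with the standard elements it forms a basis of $B$. Every basis element $b$ satisfies $b=1_ab1_{a'}$ for a unique pair $a,a'\in\{0,\dots,q\}$. Call $b$ \emph{mixed} if $a\ne a'$. Mixed elements lie in $J$.

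Fix basis elements with $f(b_1,\dots,b_n)\ne0$, numbered so that $b_1,\dots,b_s\in J$. Replacing $f$ by a consequence, we may assume that it involves only the variables $x_{i,\deg b_i}$. Some product of the $b_i$ is nonzero, and by \eqref{eq:full} it passes through every $D_a$. So one of two cases occurs.
\begin{enumerate}
\item[(i)] No $b_i$ is mixed. Then $q=1$ and $f(b_1,\dots,b_n)\in1_1B$.
\item[(ii)] For every $a\ge1$ there is a mixed $b_i$ with $1_ab_i=b_i$ or $b_i1_a=b_i$.
\end{enumerate}
For every $a\ge1$ choose an idempotent $\varepsilon_a=1\otimes e_{ll}\in D_a$ as follows. In case (i) we require $\varepsilon_1f(b_1,\dots,b_n)\ne0$. In case (ii) we require $\varepsilon_ab_i=b_i$ or $b_i\varepsilon_a=b_i$ for the mixed element just mentioned.

For every $t=0,\dots,s$ and every standard element $\beta_h\otimes e_{ij}$ of $D_a$, introduce three new homogeneous variables $y,x,y'$. Assign to them the values
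\[
1\otimes e_{li},\qquad \beta_h\otimes e_{ij},\qquad \beta_h^{-1}\otimes e_{jl},
\]
and give them the degrees of these values. Then $yxy'$ takes the value $\varepsilon_a$. It takes the value $0$ if $x$ is given any other standard element of the same degree as its value. Let $w_a$ be the product of all these words $yxy'$ for the given $a$; it has degree $e$. Let $X_t$ be the set of the $d$ middle variables belonging to $t$, for all $a$ together.

In case (i) let $\tilde f=w_1f$. In case (ii) obtain $\tilde f$ from $f$ by multiplying, for every $a$, the variable of the chosen $b_i$ by $w_a$ on the appropriate side. In both cases $\tilde f$ is nonzero on the assigned values.

\emph{Step 3: alternation.} Regard $\tilde f$ as a multilinear function of arbitrary elements of $B$, as in Section \ref{sec:start}. Let $\kappa$ be its alternation in each of the sets of arguments
\[
X_0,\quad X_1\cup\{x_1\},\quad\dots,\quad X_s\cup\{x_s\}.
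\]
Only the indices of the variables are permuted, so $\kappa$ is homogeneous and lies in $\langle f\rangle\subseteq\Id(A_1)$. We claim that on the assigned values only the identity permutation contributes.

Consider a nonzero term. By \eqref{eq:full}, each of the first $s$ arguments of $f$ contains a factor from $J$. Suppose that some $b_t$, $t\le s$, has been moved. Its former place is now occupied by a standard element, so the $t$th argument of $f$ must get its factor from $J$ through an attached word $w_a$. Words are attached only to mixed elements, hence $b_t$ is mixed. But $b_t$ now stands between two elements of one summand $D_{a'}$, and $1_{a'}b_t1_{a'}=0$. This is a contradiction. So $b_1,\dots,b_s$ stay in place, and then the factors $y,y'$ force all the standard elements to stay in place. Hence $\kappa\notin\Id(B)$.

Finally, number the arguments so that $X_0$ comes first. In a nonzero evaluation of $\kappa$ on basis elements, each of the $s$ alternating sets of size $d+1$ contains an element of $J$. Since $J^{s+1}=0$, the value of $\kappa$ depends on its first $d$ arguments only through their images in $B/J$. It is alternating in these arguments and $\dim B/J=d$. This gives \eqref{eq:absorb}.
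\end{proof}

\section{The ring of traces}\label{sec:trace}

\emph{From now until the end of Section \ref{sec:spec} we fix $A,A_1,B,\kappa,d,\rho$ as in Proposition \ref{prop:kemer}, and write $\Gamma=\Id(A)$.}

Let $R$ and $\cL$ be the images of $\cF$ and of $\langle\kappa\rangle$ in $B\otimes S_B$. Since $\kappa\in\Id(A_1)$, we have
\begin{equation}\label{eq:layer}
\cL\cong(\Gamma+\langle\kappa\rangle)/\Gamma .
\end{equation}
Let $C_B\subseteq S_B$ be the unital algebra generated by the elements $\tr\rho(z)$, $z\in R$. Every $C_B(r)$ is finitely generated, being a quotient of the ring of invariants of finitely many $d\times d$ matrices. By multilinearity, \eqref{eq:absorb} holds for elements of $B\otimes S_B$. Therefore $\cL$ is a $C_B$-module.

\begin{lem}\label{lem:length}
There is an integer $l$ and a multilinear identity
\begin{equation}\label{eq:length}
z_1\cdots z_l=\sum_\nu\tau_\nu w_\nu ,
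\end{equation}
valid for all $z_i\in B\otimes S_B$. Here $w_\nu$ is a nonempty product of fewer than $l$ of the $z_i$, and $\tau_\nu$ is a constant times a product of factors $\tr\rho(w)$, with $w$ a product of the remaining $z_i$. Consequently $C_B(r)R(r)$ and $\cL(r)$ are finite $C_B(r)$-modules.
\end{lem}

\begin{proof}
If $\chi_z$ is the characteristic polynomial of $\rho(z)$, then $z\chi_z(z)\in J\otimes S_B$. Hence $(z\chi_z(z))^{s+1}=0$. So the algebra generated by the $\xi_i$ over their ring of traces is nil of bounded index modulo the multiples of traces. By the Nagata--Higman theorem this quotient is nilpotent. Thus some product $\xi_1\cdots\xi_l$ is a sum of multiples of traces, and the multilinear part of this relation is \eqref{eq:length}. It follows that the words of length less than $l$ generate $C_B(r)R(r)$, and $\cL(r)$ is a submodule.
\end{proof}

\begin{lem}\label{lem:null}
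Let $M$ be a finite module over a finitely generated commutative $\CC$-algebra $Z$. There is a $\nu$ such that $\bigcap_\fm\fm^\nu M=0$, where $\fm$ runs over the maximal ideals of $Z$.
\end{lem}

\begin{proof}
This is known \cite{EH}, and we recall a proof. By primary decomposition we may assume that $M$ has a single associated prime $P$. Choose a polynomial subring $Z_0\subseteq Z$ which maps isomorphically onto a Noether normalization of $Z/P$. Then $M$ is finite and torsion free over $Z_0$. Hence $\bigcap\mathfrak nM=0$, where $\mathfrak n$ runs over the maximal ideals of $Z_0$. If $M$ has $\nu$ generators over $Z_0$, each $Z$-module $M/\mathfrak nM$ has dimension at most $\nu$. It is therefore a direct sum of modules, each killed by some $\fm^\nu$.
\end{proof}

\begin{prop}\label{prop:next}
There is an algebra $A'\preceq A$ with $\Id(A')=\Gamma+\langle\kappa\rangle$.
\end{prop}

\begin{proof}
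Let $r=\dim B$, $Z=C_B(r)$ and $\cE=ZR(r)$. Then $\cL(r)$ is a graded ideal of $\cE$ and a $Z$-submodule. Put $\bar\cE=\cE/\cL(r)$ and $\Gamma_1=\Id(B)+\langle\kappa\rangle$. We claim that $\Id(\bar\cE)=\Gamma_1$.

The algebra $\bar\cE$ contains $R(r)/\cL(r)=\cF(r)/\Gamma_1(r)$ and is spanned by it over $Z$. So $\Id(\bar\cE)$ contains $\Gamma_1$ and agrees with it in the first $r$ variables. The quotient $\Id(\bar\cE)/\Gamma_1$ is a subquotient of $B\otimes S_B$. By the Cauchy formula, its irreducible constituents under linear substitutions correspond to partitions with at most $r$ rows. As it vanishes in $r$ variables, it is zero.

By Lemma \ref{lem:null}, $\bar\cE$ embeds in the product of the graded algebras $\bar\cE/\fm^\nu\bar\cE$, whose dimensions are bounded. By Lemma \ref{lem:finite}, a product $B'$ of finitely many of them has $\Id(B')=\Gamma_1$.

Let $B_0$ be one of these factors and let $\varphi:\cE\to B_0$ be the quotient map. We show that $B_0\preceq B$. Choose traces of words which generate the algebra $Z$, and words $w_i$ which generate the $Z$-module $\cE$. Let $Z_\Lambda$ be the $\Lambda$-algebra generated by those traces, and let $\cE_\Lambda=\sum_iZ_\Lambda w_i$. Denote by $B_\Lambda$, $B_{0,\Lambda}$ and $S_\Lambda$ the $\Lambda$-forms of $B$, $B_0$ and $S_B(r)$ given by the chosen bases. For large $\Lambda$, the module $\cE_\Lambda$ is a graded subring of $B_\Lambda\otimes S_\Lambda$ and $\varphi(\cE_\Lambda)=B_{0,\Lambda}$. Indeed, this only requires $\Lambda$ to contain the coefficients of finitely many elements and relations, and the matrices of the generators of $Z$ acting on $B_0$.

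By Lemma \ref{lem:HR} we may assume that $(B_\Lambda\otimes S_\Lambda)/\cE_\Lambda$ is free. Then $\cE_\Lambda\otimes_\Lambda K$ is a graded subalgebra of $B_\sigma\otimes S_{B_\sigma}$ which maps onto $(B_0)_\sigma$. Since $K$ is infinite, $B_\sigma\otimes S_{B_\sigma}$ satisfies all the graded identities of $B_\sigma$. So $B_0\preceq B$, and therefore $B'\preceq B$.

Take $A'=A_1\times B'$. Since $\langle\kappa\rangle\subseteq\Id(A_1)$, the modular law gives $\Id(A')=\Id(A_1)\cap\Gamma_1=\Gamma+\langle\kappa\rangle$.
\end{proof}

\section{$GL_r(K)$ representations}\label{sec:GL}

\subsection{Induced modules}

The group $GL_r(K)$ acts on our spaces $M(r)$ by linear substitutions. A \emph{highest weight vector} is a multihomogeneous element fixed by all the substitutions $x_j\mapsto x_j+tx_i$ with $i<j$. Its weight is its multidegree. For a partition $\lambda$ with at most $r$ rows, let $\nabla_\lambda$ be the induced (Schur) module of highest weight $\lambda$. We need four standard facts; see \cite[I.3.4, II.2, II.5.11, II.14.20]{Ja} and \cite{Gre}.
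\begin{enumerate}
\item[(a)] The dimension of $\nabla_\lambda$ does not depend on $K$. All its weights are $\le\lambda$ in the dominance order, and $\lambda$ has multiplicity one. In characteristic zero $\nabla_\lambda$ is irreducible.
\item[(b)] If all the weights of a module $Q$ are $\le\lambda$, then every linear map from the $\lambda$-weight space of $Q$ to that of $\nabla_\lambda$ extends uniquely to a module homomorphism $Q\to\nabla_\lambda$.
\item[(c)] The multiplication map $\nabla_\lambda\otimes\nabla_\mu\to\nabla_{\lambda+\mu}$ is surjective, in every characteristic.
\item[(d)] If $|\lambda|!\neq0$ in $K$, then a nonzero highest weight vector of weight $\lambda$ in a polynomial module generates a copy of $\nabla_\lambda$.
\end{enumerate}

\subsection{Specialization in any number of variables}

Let $U$ be a finite dimensional complex vector space, and let $\rho_g:U\to M_d(\CC)$, $g\in G$, be linear maps. Let $C\subseteq S_U$ be the unital algebra generated by the traces of products of the matrices $\rho_g(\xi_i)$. Let $V$ be the span of the $x_i$, let $W$ be a finite direct sum of tensor powers $V^{\otimes j}$ with $j\ge0$, and put $M=S_U\otimes W$. After a choice of basis of $U$, the same definitions over $K$ give $C_\sigma$ and $M_\sigma$.

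\begin{prop}\label{prop:pol}
Let $L\subseteq M$ be a $C$-submodule stable under linear substitutions, such that every $L(r)$ is a finite $C(r)$-module. There are $v_1,\dots,v_b\in L$ such that the following holds for almost all $\sigma$. If $L'\subseteq M_\sigma$ is a $C_\sigma$-submodule which is stable under linear substitutions and contains all the $(v_j)_\sigma$, then $|L'|\ge|L|$.
\end{prop}

\begin{proof}
By the Cauchy and Pieri formulas there is an $r_0$ such that every irreducible constituent of every $M(r)$ has at most $r_0$ rows. So for $r\ge r_0$, the highest weight vectors of $L(r)$ are those of $L(r_0)$. Let $m_\lambda$ be the dimension of the space of those of weight $\lambda$. Then
\begin{equation}\label{eq:dimL}
\dim L(r)_n=\sum_{\lambda\vdash n}m_\lambda\dim\nabla_\lambda\qquad(r\ge r_0).
\end{equation}

If a complex reductive group acts rationally on a finitely generated commutative algebra, then the invariants of a maximal unipotent subgroup are finitely generated \cite[Theorem 9.4]{Gro}. Apply this to $C(r_0)\oplus L(r_0)$, in which $L(r_0)$ is an ideal of square zero. We get highest weight vectors $c_1,\dots,c_a\in C(r_0)$ and $v_1,\dots,v_b\in L(r_0)$ such that the \emph{products}
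\[
\omega=c_{i_1}\cdots c_{i_t}v_j\qquad(t\ge0)
\]
span the highest weight vectors of $L(r_0)$.

Choose $\Lambda$ so that the $v_j$ have coefficients in $\Lambda$ and the $c_i$ are polynomials in traces with coefficients in $\Lambda$. Assume also that $n_1!$ is invertible in $\Lambda$, where $n_1$ is the largest degree of a $c_i$ or a $v_j$. Apply Lemma \ref{lem:HR} to the submodule $H=\sum_j\Lambda[c_1,\dots,c_a]v_j$ of the $\Lambda$-form of $M(r_0)$. After enlarging $\Lambda$, every weight component of $H$ is a direct summand. Therefore, for every $\sigma$ and every $\lambda$,
\begin{equation}\label{eq:rank}
\text{the $\omega_\sigma$ of weight $\lambda$ span a space of dimension $m_\lambda$.}
\end{equation}

Fix $\sigma$, $r\ge r_0$ and $n$. Let $\omega$ be a product of weight $\lambda\vdash n$ with $\omega_\sigma\ne0$. The specializations of its factors are highest weight vectors for $GL_r(K)$, of weights $\mu_0,\dots,\mu_t$, say. By (d), they generate copies of the $\nabla_{\mu_i}$ inside $C_\sigma(r)$ and $L'(r)$. Multiplication gives a homomorphism
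\[
T_\omega=\nabla_{\mu_0}\otimes\dots\otimes\nabla_{\mu_t}\longrightarrow L'(r)_n .
\]
All the weights of $T_\omega$ are $\le\lambda$. Its $\lambda$-weight space is a line, which maps onto $K\omega_\sigma$.

Order the partitions of $n$ lexicographically; this refines the dominance order. Let $Q_\lambda$ be the sum of the images of the $T_\omega$ for which the weight of $\omega$ precedes or equals $\lambda$. Let $Q_\lambda^-$ be the corresponding sum with $\lambda$ excluded. The weight $\lambda$ does not occur in $Q_\lambda^-$. So all the weights of $\bar Q=Q_\lambda/Q_\lambda^-$ are $\le\lambda$, and by \eqref{eq:rank} its $\lambda$-weight space $Y$ has dimension $m_\lambda$.

By (b), there is a homomorphism $\bar Q\to\nabla_\lambda\otimes Y$ which is the identity on $Y$. Let $\omega$ have weight $\lambda$. By the uniqueness in (b), the composite $T_\omega\to\nabla_\lambda\otimes Y$ is, up to a nonzero scalar, the multiplication map $T_\omega\to\nabla_\lambda$ tensored with the vector $\omega_\sigma$. By (c), its image is $\nabla_\lambda\otimes\omega_\sigma$. These vectors span $Y$, so $\bar Q$ maps onto $\nabla_\lambda\otimes Y$. Hence $\dim\bar Q\ge m_\lambda\dim\nabla_\lambda$. Summing over $\lambda$ and using (a) and \eqref{eq:dimL}, we get $\dim L'(r)_n\ge\dim L(r)_n$.
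\end{proof}

\section{Specializing one layer}\label{sec:spec}

Let $\Sigma$ be a finite basis of $\Gamma$. The layer $\cL$ has two natural counterparts over $K$. The first is defined by identities and the second by evaluations:
\[
\widehat\cL_\sigma=\langle\Sigma_\sigma,\kappa_\sigma\rangle/\langle\Sigma_\sigma\rangle,
\qquad
\cL_\sigma=\text{the image of $\langle\kappa_\sigma\rangle$ in $B_\sigma\otimes S_{B_\sigma}$}.
\]
Since $\Sigma\subseteq\Id(B)$, evaluation gives a surjection $\widehat\cL_\sigma\to\cL_\sigma$ for almost all $\sigma$. We prove that it is bijective by showing that $|\widehat\cL_\sigma|\le|\cL|\le|\cL_\sigma|$.

\subsection{The lower bound}

\begin{lem}\label{lem:lower}
$|\cL_\sigma|\ge|\cL|$ for almost all $\sigma$.
\end{lem}

\begin{proof}
In Proposition \ref{prop:pol} take $U=B$ and $\rho_g(b)=\rho(b_g)$, so that $C=C_B$. Take $M=B\otimes S_B$ and $L=\cL$. The hypotheses hold by Lemma \ref{lem:length}. The identity \eqref{eq:absorb} specializes, so $\cL_\sigma$ is a $C_\sigma$-module. It is stable under linear substitutions. Each $v_j$ is the value of a polynomial in $\langle\kappa\rangle$, so $(v_j)_\sigma\in\cL_\sigma$ for almost all $\sigma$.
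\end{proof}

\subsection{Symmetric tensors and matrix invariants}

Now take $U=M_d(\CC)^G$, with the coordinate projections as the maps $\rho_g$. Then the $\rho_g(\xi_i)$ are independent generic matrices, one for each variable $x_{i,g}$. In the rest of this section $C$ and $C_\sigma$ denote their rings of traces. For $z\in\cF_K$ we write $\tr(z)\in C_\sigma$ for the trace of the value of $z$ on these matrices. Every substitution acts on $C_\sigma$. Since $C_\sigma$ is spanned by specializations of products of traces, we have $|C_\sigma|\le|C|$ in every multidegree.

Let $\cT$ be the algebra of symmetric tensors in $(\cF^1_K)^{\otimes d}$. For $z\in\cF_K$ put
\[
\delta_z=z\otimes1\otimes\dots\otimes1+\dots+1\otimes\dots\otimes1\otimes z\in\cT .
\]

\begin{lem}\label{lem:sym}
Suppose that $d!\ne0$ in $K$.
\begin{enumerate}
\item $\cT$ is spanned by the products of at most $d$ elements $\delta_z$, the empty product included.
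\item The commutator ideal of $\cT$ is $I=\sum_{z,w}\delta_{[z,w]}\cT$.
\item The assignment $\delta_z\mapsto\tr(z)$ induces an isomorphism $\cT/I\to C_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbit sums of the tensors $w_1\otimes\dots\otimes w_j\otimes1\otimes\dots\otimes1$, where the $w_i$ are nonempty words, form a basis of $\cT$. The product $\delta_{w_1}\cdots\delta_{w_j}$ equals this orbit sum times a divisor of $d!$, plus orbit sums with smaller $j$. This proves (1). Part (2) follows from (1) and the formula $[\delta_z,\delta_w]=\delta_{[z,w]}$, which also shows that $I$ is a two sided ideal.

For (3) we use a theorem of Vaccarino \cite{Va}, which rests on work of Donkin and Zubkov (see also \cite{DP}). It states that over an infinite field, $z^{\otimes d}\mapsto\det(z)$ induces an isomorphism from the abelianization of the algebra of symmetric $d$-tensors over a unital free algebra onto the ring of invariants of the corresponding generic $d\times d$ matrices. The coefficient of $t$ in $(1+tz)^{\otimes d}$ is $\delta_z$, so $\delta_z$ maps to $\tr(z)$. By (1), the image is $C_\sigma$.
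\end{proof}

\subsection{The upper bound}

\begin{lem}\label{lem:upper}
$|\widehat\cL_\sigma|\le|\cL|$ for almost all $\sigma$.
\end{lem}

\begin{proof}
\emph{Step 1: a surjection onto $\widehat\cL_\sigma$.} Assume that $d!$ is invertible in $\Lambda$. Put $E_K=\cF_K^1\otimes\cF_K^{\otimes k}\otimes\cF_K^1$, and define a surjection $\pi:E_K\to\widehat\cL_\sigma$ by
\[
\pi(u\otimes u_1\otimes\dots\otimes u_k\otimes u')=u\,\kappa_\sigma(u_1,\dots,u_k)\,u' .
\]
The algebra $\cT$ acts on $E_K$ by left multiplication on the factors $u_1,\dots,u_d$. By \eqref{eq:absorb} and \eqref{eq:layer}, the polynomial
\[
\sum_{i=1}^d\kappa(x_1,\dots,[x_{k+1},x_{k+2}]x_i,\dots,x_k)
\]
lies in $\Gamma$. By Lemma \ref{lem:easy}, its specialization lies in $\langle\Sigma_\sigma\rangle$ for almost all $\sigma$. Then $\pi(IE_K)=0$. By Lemma \ref{lem:sym} there is a well defined linear surjection
\[
\Pi_\sigma:C_\sigma\otimes E_K\to\widehat\cL_\sigma,\qquad
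\Pi_\sigma\bigl(\tr(z_1)\cdots\tr(z_t)\otimes\mathbf u\bigr)=\pi(\delta_{z_1}\cdots\delta_{z_t}\mathbf u).
\]
It commutes with substitutions and preserves multidegrees.

Over $\CC$ the same construction gives $\Pi:C\otimes E_\CC\to\cL$. By \eqref{eq:absorb}, $\Pi$ is $C$-linear, where $C$ acts on $\cL$ through its quotient $C_B$. So $\cK=\ker\Pi$ is a $C$-submodule.

\emph{Step 2: specializing relations.} We do not yet know that $\ker\Pi_\sigma$ is a $C_\sigma$-submodule, so we work with
\[
\cK_\sigma=\{v\in C_\sigma\otimes E_K:\ \Pi_\sigma(C_\sigma v)=0\},
\]
which is one. Let $y_1,\dots,y_d$ be variables $x_i$ that do not occur in $v$. We claim that $v\in\cK_\sigma$ if and only if
\begin{equation}\label{eq:test}
\Pi_\sigma\bigl(\tr(y_1)\cdots\tr(y_t)\,v\bigr)=0\qquad\text{for }t=0,\dots,d .
\end{equation}
Indeed, we may substitute arbitrary polynomials for the $y_i$ in \eqref{eq:test}, and by Lemma \ref{lem:sym} the products of at most $d$ traces span $C_\sigma$. We may substitute for the variables of $v$ at the same time. Hence $\cK_\sigma$ is stable under all substitutions.

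Now let $v\in\cK$, and write it as a combination of products of traces tensored with tuples of words. Over $\CC$, the conditions \eqref{eq:test} hold and say that $d+1$ specific polynomials lie in $\langle\Sigma\rangle$. Lemma \ref{lem:easy} therefore gives:
\begin{equation}\label{eq:lift}
\text{if $v\in\cK$, then $v_\sigma\in\cK_\sigma$ for almost all $\sigma$.}
\end{equation}

\emph{Step 3: bounding the length of words.} Let $W_K\subseteq E_K$ be spanned by the tuples of words of length less than $l$, with $l$ as in Lemma \ref{lem:length}. It is a finite direct sum of tensor powers of the span of the $x_i$.

Place the difference of the two sides of \eqref{eq:length}, with $z_i=x_i$, in one of the $k+2$ positions of $E_\CC$, and move the traces into $C$. Fill the other positions with new variables, allowing also $1$ in the two outer positions. This gives finitely many elements of $\cK$. By \eqref{eq:lift}, we may assume that their specializations lie in $\cK_\sigma$.

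A word of length at least $l$ is a product of $l$ nonempty words. So, modulo $\cK_\sigma$, a tuple containing such a word is a $C_\sigma$-combination of tuples of smaller total length. By induction, $\Pi_\sigma$ maps $C_\sigma\otimes W_K$ onto $\widehat\cL_\sigma$. In the same way $\Pi$ maps $C\otimes W_\CC$ onto $\cL$.

\emph{Step 4: counting.} Apply Proposition \ref{prop:pol} to
\[
L=\cK\cap(C\otimes W_\CC)\subseteq S_U\otimes W_\CC .
\]
Each $L(r)$ is finite over the Noetherian ring $C(r)$. By \eqref{eq:lift}, for almost all $\sigma$ the module $L'=\cK_\sigma\cap(C_\sigma\otimes W_K)$ contains all the $(v_j)_\sigma$. So $|L'|\ge|L|$. Since $L'\subseteq\ker\Pi_\sigma$, for all $n$ and all large $r$ we obtain
\begin{align*}
\dim\widehat\cL_\sigma(r)_n&\le\dim(C_\sigma\otimes W_K)(r)_n-\dim L'(r)_n\\
&\le\dim(C\otimes W_\CC)(r)_n-\dim L(r)_n=\dim\cL(r)_n .\qedhere
\end{align*}
\end{proof}

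\subsection{The final step}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem is false. By Theorem \ref{thm:specht} there is a counterexample $A$ with $\Gamma=\Id(A)$ maximal. Clearly $A\ne0$. Take $B$ and $\kappa$ from Proposition \ref{prop:kemer}, and $A'$ from Proposition \ref{prop:next}. The $T$-ideal $\Id(A')$ has the basis $\Sigma\cup\{\kappa\}$ and is strictly larger than $\Gamma$, so the theorem holds for $A'$. For almost all $\sigma$ we therefore have
\[
\Id(A_\sigma)\subseteq\Id(A'_\sigma)=\langle\Sigma_\sigma,\kappa_\sigma\rangle
\qquad\text{and}\qquad
\Id(A_\sigma)\subseteq\Id(B_\sigma).
\]
By Lemmas \ref{lem:lower} and \ref{lem:upper}, we may also assume that the surjection $\widehat\cL_\sigma\to\cL_\sigma$ is injective.

Let $f\in\Id(A_\sigma)$. By the first inclusion, $f$ defines a class in $\widehat\cL_\sigma$. By the second, this class maps to zero in $\cL_\sigma$. Hence $f\in\langle\Sigma_\sigma\rangle$. Together with Lemma \ref{lem:easy}, this shows that $\Id(A_\sigma)=\langle\Sigma_\sigma\rangle$ for almost all $\sigma$, a contradiction.
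\end{proof}

\section{General case}\label{sec:general}

We first remove the auxiliary ring $\Lambda$ from Theorem \ref{thm:main}.

\begin{lem}\label{lem:descent}
Let $\Lambda_0\subseteq\CC$ be a finitely generated subring containing the structure constants of a finite dimensional graded complex algebra $A$. Then $\Id(A)$ has a finite basis with coefficients in $\Lambda_0$. For any such basis $\Sigma$ there is a nonzero $\theta\in\Lambda_0$ with the following property. For every $\sigma:\Lambda_0\to K$ with $\sigma(\theta)\ne0$, we have $\Id(A_\sigma)=\langle\Sigma_\sigma\rangle$, and $A_\sigma$ has the same Hilbert series as $A$.
\end{lem}

\begin{proof}
The homogeneous multilinear identities of a given degree are the solutions of a linear system over $\Lambda_0$. With Theorem \ref{thm:specht} this gives the first claim.

Let $\Lambda\supseteq\Lambda_0$ be as in Theorem \ref{thm:main} and Lemma \ref{lem:easy}. There is a nonzero $\theta\in\Lambda_0$ such that every $\sigma:\Lambda_0\to K$ with $\sigma(\theta)\ne0$ extends to a homomorphism from $\Lambda$ to the algebraic closure $\bar K$ \cite[Proposition 5.23]{AM}. So the conclusion holds for $A_\sigma\otimes\bar K$. Since $K$ is infinite, both $\Id(A_\sigma)$ and $\langle\Sigma_\sigma\rangle$ commute with extension of scalars. Hence it holds over $K$.
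\end{proof}

\begin{proof}[Proof of Theorem (A)]
There are finitely many ways to assign degrees to $N$ basis elements, so fix one. The structure constants of graded associative algebras with such a basis are the points of a finitely generated commutative ring $\mathcal O$. That is, these algebras over $K$ correspond to the homomorphisms $\mathcal O\to K$.

Call an ideal $\mathfrak a\subseteq\mathcal O$ \emph{good} if there are $p_0$, $n_0$ and a finite list for which the theorem holds for all homomorphisms vanishing on $\mathfrak a$. We must show that $0$ is good. If it is not, let $\mathfrak a$ be maximal among the ideals that are not good. It is prime, because a homomorphism to a field which kills $xy$ kills $x$ or $y$. The ring $\Lambda_0=\mathcal O/\mathfrak a$ has characteristic zero, since otherwise we could take $p_0$ to be its characteristic.

Embed $\Lambda_0$ in $\CC$. This defines a graded complex algebra of dimension $N$, to which we apply Lemma \ref{lem:descent}. The lemma covers all the homomorphisms $\Lambda_0\to K$ which do not kill $\theta$. The others vanish on an ideal strictly larger than $\mathfrak a$, and that ideal is good. So $\mathfrak a$ is good, a contradiction.
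\end{proof}

\begin{proof}[Proof of Theorem (B)]
Apply Lemma \ref{lem:descent} with $G$ trivial, $A=M_m(\CC)$ and $\Lambda_0=\ZZ$, and let $p\nmid\theta$. This gives (1). Each multihomogeneous component of the ring of generic matrices over $\ZZ$ is a free abelian group of finite rank. By the equality of Hilbert series, its image over $\mathbb F_p$ has dimension equal to that rank. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem (C)]
Let $p\nmid|G|$, and let $\zeta\in\CC$ be a primitive root of unity of order $|G|$. The classification of \cite{BSZ} is valid in such a characteristic, so $A\cong K^\mu H\otimes M_m(K)$. The cocycle $\mu$ may be chosen with values in the roots of unity of order dividing $|G|$, and these lift uniquely along a homomorphism $\sigma:\ZZ[\zeta]\to K$. Thus $A\cong(A_0)_\sigma$, where $A_0$ is one of finitely many $G$-simple complex algebras defined over $\ZZ[\zeta]$.

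Apply Lemma \ref{lem:descent} to each of them. If $p$ divides the norm of none of the resulting elements $\theta$, then $c_n^G(A)=c_n^G(A_0)$ for all $n$. By \cite[Theorem B]{KS},
\[
c_n^G(A_0)\sim\alpha\, n^{\frac{1-\dim(A_0)_e}{2}}(\dim A_0)^n ,
\]
and the homogeneous components of $A$ and $A_0$ have the same dimensions.
\end{proof}

\section{Example}\label{sec:example}

We close by showing that the bound $p_0$ in Theorem (A) cannot be independent of $N$, even when $G$ is trivial. Let $K$ have characteristic $p$, and let $A$ be the ideal generated by $t_1$ and $t_2$ in
\[
K[t_1,t_2]/(t_1^p,\,t_2^2).
\]
Then $\dim A=2p-1$. Since the $p$th power map is additive, $A$ satisfies the identity $x^p=0$.

On the other hand, $t_1^{p-1}t_2\ne0$. So the coefficients of a multilinear identity of $A$ of degree at most $p$ sum to zero, and such an identity holds in every commutative algebra. It follows that $tK[t]/(t^{p+1})$ satisfies all the multilinear identities of $A$. It does not satisfy $x^p=0$. Hence $Id(A)$ is not generated by multilinear polynomials, and $p_0\ge p$ for $N=2p-1$.

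\end{document}
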